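\documentclass[a4paper, oneside, 11pt]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{q}{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\TT{\mathbb T}
\renewcommand{\d}{\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\S}{\operatorname{S}}
\newcommand{\T}{\operatorname{T}}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
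\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}

\title[Hamiltonian isotopic symplectizations and tori]{Contactomorphisms with Hamiltonian isotopic symplectizations, and symplectic forms on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\geq 3$, the standard contact $\S^1\times \S^{2n-2}$ has infinitely many formally trivial contact mapping classes whose lifts to the symplectization are Hamiltonian isotopic to the identity. The obstruction which separates them also applies to the standard torus $\TT^{2n}$. Every symplectomorphism of $\TT^{2n}$ acting trivially on homology is topologically isotopic to the identity, and $\TT^{2n}$ carries infinitely many cohomologous, formally homotopic, pairwise non-isotopic symplectic forms.
\end{abstract}

\maketitle

\tableofcontents

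\section{Introduction}

The symplectization $\S M$ of a cooriented contact manifold $(M,\xi)$ is the principal $\R$-bundle of positive covectors with kernel $\xi$. A contactomorphism $\psi$, always assumed to preserve the coorientation, lifts to an equivariant symplectomorphism $\S\psi$. Contact isotopies of $M$ are the same thing as equivariant Hamiltonian isotopies of $\S M$. One may ask how much is lost when equivariance is dropped.

\begin{q}
If $\S\psi$ is Hamiltonian isotopic to the identity, must $\psi$ be contact isotopic to the identity?
\end{q}

Courte gave negative answers to the corresponding questions for contact manifolds \cite{Cou14,Cou16a} and for Legendrian submanifolds \cite{Cou16b}. His examples come from h-cobordisms and are told apart by their underlying smooth or formal data. Counterexamples of the same nature exist for contactomorphisms, because Cieliebak and Eliashberg \cite{CE12} realize every smooth pseudo-isotopy symplectically. The contact content of the question lies in the case where $\psi$ is \emph{formally isotopic to the identity}. By this we mean that $\psi$ is the end of a smooth isotopy $\psi_s$ such that the loop $(\psi_s)_*\xi$ is contractible among almost contact structures. In that case neither smooth topology nor any invariant of the Hamiltonian isotopy class of $\S\psi$ can help. For comparison, the exotic contactomorphisms of Massot and Niederkr\"uger \cite{MN16} are already non-trivial in the symplectization.

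\begin{thm}\label{thm:contact}
Let $n\geq 3$ and let $M=\S^1\times \S^{2n-2}$ be the contact boundary of $\T^*\S^1\times\C^{n-1}$. The contact isotopy classes of contactomorphisms $\psi$ of $M$ such that
\begin{itemize}
\item $\psi$ is formally isotopic to the identity, and
\item $\S\psi$ is Hamiltonian isotopic to the identity
\end{itemize}
form a group which surjects onto an infinite direct sum of copies of $\Z/2$.
\end{thm}

The Whitehead group of $\pi_1M=\Z$ is zero, and the invariant we use is the Hatcher--Wagoner obstruction. We show that it vanishes for symplectomorphisms of quotients of $\R^{2n}$ by translations. This covers tori, for which two questions have long been open. McDuff and Salamon \cite{MS} ask whether a symplectomorphism of $\TT^{2n}$ acting trivially on homology is isotopic to the identity (see \cite{HT05}). The other question is whether cohomologous symplectic forms on $\TT^{2n}$ are isotopic (see \cite{Sal13}). For $n\geq3$, the diffeomorphisms acting trivially on homology form infinitely many isotopy classes, even topologically \cite{Hat78,HS76}.

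\begin{thm}\label{thm:torus}
Let $n\geq 3$ and let $\omega$ be the standard symplectic form on $\TT^{2n}=\R^{2n}/\Z^{2n}$.
\begin{enumerate}
\item A symplectomorphism which is smoothly pseudo-isotopic to the identity is smoothly isotopic to the identity.
\item The symplectomorphisms acting trivially on homology are all topologically isotopic to the identity, and they lie in finitely many smooth isotopy classes.
\item There are infinitely many symplectic forms on $\TT^{2n}$, all diffeomorphic to $\omega$, cohomologous to $\omega$ and homotopic to $\omega$ among non-degenerate $2$-forms, no two of which are joined by a path of cohomologous symplectic forms.
\end{enumerate}
\end{thm}

The first cohomologous non-isotopic forms on a closed manifold were found by McDuff \cite{McD87} using holomorphic spheres, of which a torus has none. Hajduk and Tralle \cite{HT05} found diffeomorphisms of tori which are not isotopic to symplectomorphisms, by an obstruction at the level of almost complex structures. As far as we know, (3) gives the first non-isotopic symplectic forms on a torus with the same cohomological and formal data. We do not settle the smooth version of the question of McDuff and Salamon: (2) reduces it to a finite group. Our method also leaves open the symplectization question in dimension three, for which see \cite{Iid26}.

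Both theorems rest on theorem \ref{thm:vanishing}, whose proof uses Chaperon's generating functions \cite{Cha84}. The idea that generating functions carry pseudo-isotopy invariants is due to Eliashberg and Gromov \cite{EG98}. It has been developed for Legendrians by \'Alvarez-Gavela and Igusa \cite{AGI19} and in announced work of Eliashberg and Kragh (see \cite[Remark 1.7]{Kra18}), and for families of nearby Lagrangians by Courte and Porcelli \cite{CP25}. What we add is a deformation without fixed points from a conjugate of a translation to the translation itself (lemma \ref{lem:fixed}).

\section{Pseudo-isotopies and the Hatcher--Wagoner invariant}

Let $(M,\xi)$ be a closed connected contact manifold. A contact form identifies $\S M$ with $M\times\R$, and we write $t$ for the last coordinate.

\begin{dfn}[\cite{CE12}]
A \emph{symplectic pseudo-isotopy} is a symplectomorphism $F$ of $\S M$ which is the identity for $t\ll0$ and is the lift of a contactomorphism $F_+$ for $t\gg0$. These maps form a group $\PP(M,\xi)$.
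\end{dfn}

The next statement is the analogue for maps of \cite[Proposition 2.7]{Cou16b}, and the cut-off argument is the one used there.

\begin{prop}\label{prop:mazur}
For a contactomorphism $\psi$ of $M$, the lift $\S\psi$ is Hamiltonian isotopic to the identity if and only if $\psi=F_+$ for some $F\in\PP(M,\xi)$.
\end{prop}

\begin{proof}
Suppose that $(H_s)_{s\in[0,1]}$ generates an isotopy from $\id$ to $\S\psi$. This isotopy preserves the two ends. Multiply $H_s$ by a function equal to $0$ for $t\ll0$ and to $1$ for $t\gg0$. The new flow is the identity near the negative end and agrees with the old one near the positive end. It is therefore defined for $s\in[0,1]$, and its time-one map is the required $F$.

Conversely, let $\mu_r$ denote the $\R$-action and put $F_r=\mu_{-r}\circ F\circ\mu_r$. On any compact set, the symplectomorphism $F_r$ is the identity for $r\ll0$ and equals $\S\psi$ for $r\gg0$. Reparametrizing $[-\infty,+\infty]$ by $[0,1]$ gives a smooth symplectic isotopy from $\id$ to $\S\psi$. At each time its vector field vanishes near the negative end, which carries all of $H^1(\S M)$. Hence the isotopy is Hamiltonian.
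\end{proof}

We now fix notation for the smooth theory. For a manifold $Z$ without boundary, let $\PP(Z)$ be the group of diffeomorphisms $P$ of $Z\times\R$ which are supported over a compact subset of $Z$, are the identity for $t\ll0$, and have the form $P_+\times\id$ for $t\gg0$. We call $P_+$ the \emph{top} of $P$. The group $\PP(Z)$ contains the group $\Diff_c(Z\times\R)$ of compactly supported diffeomorphisms. The \emph{double} $DP\in\Diff_c(Z\times\R)$ is equal to $P$ below a high level of $t$, and to the mirror image of $P$ above this level.

Near the positive end, a symplectic pseudo-isotopy reads $(x,t)\mapsto(F_+(x),t+f(x))$. Deforming $f$ to zero defines a homomorphism $\pi_0\PP(M,\xi)\to\pi_0\PP(M)$.

\begin{thm}[{\cite[Theorem 14.23]{CE12}}]\label{thm:CE}
If $\dim M\geq5$, the homomorphism $\pi_0\PP(M,\xi)\to\pi_0\PP(M)$ is surjective.
\end{thm}

For a manifold $X$ with a nowhere vanishing closed $1$-form $\alpha$, we set
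\[\EE(X,\alpha)=\{K\in C_c^\infty(X)\ :\ \alpha+\d K\text{ vanishes nowhere}\}.\]
Paths in this space are smooth and supported in a fixed compact set. By Cerf \cite{Cer70}, the map $P\mapsto t\circ P-t$ induces a bijection $\pi_0\PP(Z)\to\pi_0\EE(Z\times\R,\d t)$. If the supports of $K$ and $K'$ are separated by a level of $t$, then $K+K'$ represents the product of their classes.

Let $Q$ be a non-degenerate quadratic form on $\R^k$. Let $\beta$ be a function on $\R^k$ equal to $1$ for $|\eta|\leq1$ and to $0$ for $|\eta|\geq2$. For $K\in\EE(X,\alpha)$ and large $R$, the \emph{suspension}
\[\Sigma_QK(x,\eta)=\beta(\eta/R)\,K(x)\]
lies in $\EE(X\times\R^k,\alpha+\d Q)$, and its path component does not depend on $R$. When $(X,\alpha)=(Z\times\R,\d t)$, the coordinate $t'=t+Q(\eta)$ turns $\Sigma_QK$ into an element of $\EE(Z\times\R^k\times\R,\d t')$.

For a free abelian group $\pi$ of finite rank, let $A(\pi)$ be the quotient of the group ring $(\Z/2)[\pi]$ by the subgroup of constants. It has a basis $(e_v)$ indexed by the non-zero elements $v\in\pi$, and an involution given by $\overline{e_v}=e_{-v}$. Since $\Wh_2(\pi)=0$, the theory of Hatcher and Wagoner takes the following form.

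\begin{thm}[\cite{HW73}, see also \cite{Hat78,Igu84}]\label{thm:HW}
Let $Z$ be the interior of a compact connected manifold of dimension $\geq5$, with $\pi=\pi_1Z$ free abelian and $\pi_2Z=0$. There is a homomorphism $\theta=\theta_Z:\pi_0\PP(Z)\to A(\pi)$ with the following properties.
\begin{enumerate}
\item It is surjective, and it is bijective if $\dim Z\geq6$.
\item It is natural under open embeddings between such manifolds.
\item It is invariant under suspension: $\theta(\Sigma_QK)=\theta(K)$.
\item For $P\in\PP(Z)$, the stabilization $\sigma P\in\PP(Z\times\R)$ has top $DP$ and satisfies $\theta(\sigma P)=\theta(P)$.
\item If $Z$ is parallelizable, then $\theta(DP)=\theta(P)+\overline{\theta(P)}$.
\end{enumerate}
\end{thm}

In (3) the signature of $Q$ plays no role. Adding $Q$ only shifts the indices in a one-parameter family of functions, which changes the invariant at most by a sign.

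We shall also need the mapping class groups of tori.

\begin{thm}[{\cite[Theorem 4.1]{Hat78}, \cite{HS76}}]\label{thm:Hatcher}
Let $d\geq6$ and let $\mathcal N\subset\pi_0\Diff(\TT^d)$ be the subgroup of classes pseudo-isotopic to the identity. Then $\mathcal N$ has finite index in the kernel of $\pi_0\Diff(\TT^d)\to\GL(d,\Z)$, and it maps isomorphically onto the kernel of $\pi_0\operatorname{Homeo}(\TT^d)\to\GL(d,\Z)$.
\end{thm}

\section{Symplectomorphisms of flat manifolds}

Let $\Lambda$ be a discrete group of translations of the standard symplectic space $\R^{2n}$, with coordinates $z=(q,p)$, and put $X=\R^{2n}/\Lambda$. We identify $\Lambda$-invariant functions on $\R^{2n}$ with functions on $X$. Let $\mathcal G(X)$ be the group of symplectomorphisms $g$ of $\R^{2n}$ which commute with $\Lambda$ and whose displacement $g-\id$ has compact support in $X$. When $X$ is a torus, these are the lifts of the symplectomorphisms acting trivially on homology.

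Fix a non-zero linear function $H$ on $\R^{2n}$. Its differential descends to a closed form $\alpha$ on $X$. Its Hamiltonian flow $\varphi^a$, for the convention $\dot q=\partial_pH$, $\dot p=-\partial_qH$, is the translation by $au$ for some vector $u\neq0$. For $g\in\mathcal G(X)$ we put
\[K_g=H\circ g-H.\]
Since $\alpha+\d K_g=g^*\alpha$, this function belongs to $\EE(X,\alpha)$.

\begin{thm}\label{thm:vanishing}
For every $g\in\mathcal G(X)$ there is a non-degenerate quadratic form $Q$ on some $\R^k$ such that $\Sigma_QK_g$ is joined to $0$ by a path in $\EE(X\times\R^k,\alpha+\d Q)$.
\end{thm}

Note that $g$ is not assumed to be isotopic to the identity, and no generating function for $g$ is available. We work instead with the commutators
\begin{equation}\label{eq:commutator}
h_s=\varphi^{-s}\circ g^{-1}\circ\varphi^s\circ g.
\end{equation}
As $g^{-1}\circ\varphi^s\circ g$ is the flow of $H\circ g$, the isotopy $h_s$ is generated by the Hamiltonian $K_g\circ\varphi^s$, which has compact support in $X$.

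The proof uses two lemmas. The first one is elementary, but it is the heart of the matter.

\begin{lem}\label{lem:fixed}
Let $c>0$ satisfy $c|u|>2\sup|g-\id|$. Then $\varphi^a\circ h_s$ has no fixed point in $\R^{2n}$ if $a=s>0$, or if $a=c$ and $s$ is arbitrary.
\end{lem}

\begin{proof}
We have $\varphi^a\circ h_s=\varphi^{a-s}\circ g^{-1}\circ\varphi^s\circ g$. For $a=s>0$, this map is conjugate to a non-trivial translation. In general its distance to the translation $\varphi^a$ is at most $2\sup|g-\id|$, because $g$ and $g^{-1}$ have the same maximal displacement. This settles the case $a=c$.
\end{proof}

The second lemma is Chaperon's construction \cite{Cha84}. We include it because we need control at infinity.

\begin{lem}\label{lem:chaperon}
Let $(h_s)_{s\in[0,c]}$ be the isotopy of $\R^{2n}$ generated by a Hamiltonian $K_s$ with compact support in $X$. There are a non-degenerate quadratic form $Q$ on some $\R^k$ and a smooth family of functions $W_s:X\times\R^k\to\R$, $s\in[0,c]$, such that:
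\begin{enumerate}
\item $W_0=0$ and $\partial_sW_s(z,0)|_{s=0}=K_0(z)$;
\item $W_s(z,\eta)$ and each of its derivatives in $(s,z,\eta)$ are bounded, and for every ball $B\subset\R^k$ the restrictions of the $W_s$ to $X\times B$ vanish outside $C\times B$ for some compact $C\subset X$;
\item for all $a\in\R$, the form $a\alpha+\d Q+\d W_s$ has a zero if and only if $\varphi^a\circ h_s$ has a fixed point in $\R^{2n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an integer $m$ so large that $h_{r'}\circ h_r^{-1}$ is uniformly $C^1$-close to the identity whenever $|r'-r|\leq c/m$. If we write this map as $(q,p)\mapsto(q',p')$, then $(q',p)$ are global coordinates on its graph. The graph is given by
\begin{equation}\label{eq:generating}
q'-q=\partial_pw(q',p),\qquad p'-p=-\partial_qw(q',p),
\end{equation}
where $w$ is determined by the Hamilton--Jacobi equation $\partial_{r'}w(q',p)=K_{r'}(q',p')$ and by $w=0$ for $r'=r$. In particular $w$ is $\Lambda$-invariant and has compact support in $X$.

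For $1\leq i\leq m$, let $w_{i,s}$ be the function associated with $r=(i-1)s/m$ and $r'=is/m$. It satisfies $w_{i,0}=0$ and $\partial_sw_{i,s}|_{s=0}=K_0/m$. The translation $\varphi^a$ is also described by \eqref{eq:generating}, with the function $w_{m+1,s}=aH$. On the space of sequences $(q_i,p_i)\in\R^{2n}$ indexed by $i\in\Z/(m+1)$, consider
\[\mathcal A=\sum_{i=1}^{m+1}\big(w_{i,s}(q_{i+1},p_i)-\langle p_i,q_{i+1}-q_i\rangle\big).\]
The equations $\partial_{p_i}\mathcal A=0$ and $\partial_{q_{i+1}}\mathcal A=0$ say exactly that $(q_{i+1},p_{i+1})$ is the image of $(q_i,p_i)$ under the $i$-th map. So the critical points of $\mathcal A$ correspond to the fixed points of $\varphi^a\circ h_s$.

We now use the linear coordinates $z=(q,p)=(q_1,p_{m+1})$ and $\eta=(x_i,y_i)_{1\leq i\leq m}$, where $x_i=q_{i+1}-q_i$ and $y_i=p_i-p_{m+1}$. Then $\mathcal A=aH(z)+Q(\eta)+W_s(z,\eta)$, with
\[Q(\eta)=-\sum_{i=1}^m\langle x_i,y_i\rangle,\qquad W_s(z,\eta)=\sum_{i=1}^mw_{i,s}(q+x_1+\dots+x_i,\ p+y_i).\]
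This proves (3), and (1) and (2) can be read off the formula for $W_s$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:vanishing}]
Take $c$ as in lemma \ref{lem:fixed} and apply lemma \ref{lem:chaperon} to the isotopy \eqref{eq:commutator}, for which $K_0=K_g$. Call a pair $(a,V)$, with $a>0$ and $V:X\times\R^k\to\R$, \emph{regular} if the form $a\alpha+\d Q+\d V$ vanishes nowhere.

Let $0<\varepsilon<c$. By the two lemmas, $(a,W_s)$ is regular as $(a,s)$ runs along the broken line
\[(\varepsilon,\varepsilon)\longrightarrow(c,c)\longrightarrow(c,0).\]
This joins $(\varepsilon,W_\varepsilon)$ to $(c,0)$ through regular pairs.

Next we show that, for small $\varepsilon$, the pair $(\varepsilon,V_\tau)$ with
\[V_\tau(z,\eta)=(1-\tau)\,\varepsilon K_g(z)+\tau\,W_\varepsilon(z,\eta)\]
is regular for all $\tau\in[0,1]$. By (1) and (2) of lemma \ref{lem:chaperon}, we have the uniform estimates
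\[\partial_\eta V_\tau=O(\varepsilon),\qquad \partial_zV_\tau=\varepsilon\,\d K_g+O(\varepsilon|\eta|+\varepsilon^2).\]
At a zero of $\varepsilon\alpha+\d Q+\d V_\tau$, the first estimate and the non-degeneracy of $Q$ give $\eta=O(\varepsilon)$. The $z$-component of the form is then $\varepsilon g^*\alpha+O(\varepsilon^2)$. As $|g^*\alpha|$ has a positive lower bound, this is non-zero for small $\varepsilon$, a contradiction.

We have obtained a path of regular pairs $(a,V)$ from $(\varepsilon,\varepsilon K_g)$ to $(c,0)$, along which $V$ and $\d V$ are uniformly bounded. Replace $V$ by $V'=\beta(\eta/R)V$ with $R$ large. The pairs remain regular: nothing changes for $|\eta|<R$, and for $|\eta|\geq R$ the term $\d Q$ dominates $\partial_\eta V'$. Moreover the functions $V'$ are supported in a fixed compact set. Finally, since $Q$ is homogeneous, the functions
\[(z,\eta)\longmapsto a^{-1}V'(z,\sqrt a\,\eta)\]
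form a path in $\EE(X\times\R^k,\alpha+\d Q)$. It starts at $\beta(\sqrt\varepsilon\,\eta/R)K_g=\Sigma_QK_g$ and ends at $0$.
\end{proof}

\begin{rem}
All the choices above can be made uniformly for a compact smooth family in $\mathcal G(X)$ with supports in a fixed compact set. The map $g\mapsto\Sigma_QK_g$ is then null-homotopic on that family. For $\Lambda=0$, this says that families of compactly supported symplectomorphisms of $\R^{2n}$ are stably trivial as families of pseudo-isotopies of $\R^{2n-1}$.
\end{rem}

\section{Examples}

\paragraph{\textbf{Contactomorphisms of $\S^1\times\S^{2n-2}$}}

Let $n\geq3$ and $X=\T^*\S^1\times\C^{n-1}=\R^{2n}/\Z$, where $\Z$ translates the coordinate $q_1$. We use the Liouville field
\[p_1\partial_{p_1}+\tfrac12\sum_{i\geq2}(q_i\partial_{q_i}+p_i\partial_{p_i}).\]
Write $X=\S^1\times\R^{2n-1}$ and $M=\S^1\times\S^{2n-2}$. The Liouville flow identifies the complement of the circle $C=\S^1\times\{0\}$ with $\S M=M\times\R$. We take $H=p_n$, so that also $X=Z\times\R$ with $Z=\{H=0\}=\S^1\times\R^{2n-2}$.

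An element $g\in\Diff_c(M\times\R)$ extends by the identity to $X$. It therefore has two invariants, $\theta_M(g)$ and $\theta_Z(g)$, both in $A(\pi_1X)=A(\Z)$.

\begin{lem}\label{lem:direction}
For all $g\in\Diff_c(M\times\R)$ we have $\theta_M(g)=\theta_Z(g)$.
\end{lem}

\begin{proof}
We first show that $\theta_M(g)=0$ if $g$ is isotopic to the identity in $\Diff_c(X)$. Let $U=C\cup\{t\leq t_0\}$ be a tubular neighbourhood of $C$ which is disjoint from the support of $g$. Isotopy extension gives an exact sequence
\[\pi_1\Emb(U,X)\longrightarrow\pi_0\Diff_c(X\setminus U)\longrightarrow\pi_0\Diff_c(X).\]
As $\dim X\geq6$, general position gives $\pi_1\Emb(C,X)=\pi_1\Map(C,X)=\Z$ at the inclusion. The normal framings contribute $\pi_1\Map(\S^1,\SO(2n-1))=\Z/2$. So $\pi_1\Emb(U,X)$ is generated by two loops, the rotation of the factor $\S^1$ and the rotation of the last factor $\C$. Each is the restriction of a loop $(r_\tau)_{\tau\in[0,1]}$ of diffeomorphisms of $X$ which preserve $t$. Its image in $\pi_0\Diff_c(X\setminus U)$ is a twist $(x,t)\mapsto(r_{\rho(t)}(x),t)$, where $\rho$ is a cut-off function. Such a twist preserves $t$, so $\theta_M$ vanishes on it. This proves the claim. Consequently $\theta_M(g)$ depends only on the class of $g$ in $\pi_0\Diff_c(X)$.

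Now flow the hypersurface $\{H=1\}\simeq Z$ along the Liouville field. This gives an open embedding $j:Z\times\R\to X$ with image $\{H>0\}\subset M\times\R$. Up to a change of section of the bundle $\S M\to M$, which does not affect isotopy classes, $j$ is the product of an open embedding $Z\to M$ with the identity of $\R$. View $g$ as an element of $\Diff_c(Z\times\R)$, and let $j_*g$ be $j\circ g\circ j^{-1}$ extended by the identity. Naturality gives $\theta_M(j_*g)=\theta_Z(g)$.

On the other hand, by uniqueness of tubular neighbourhoods, $j$ is isotopic through open embeddings to the identity of $X=Z\times\R$. So $j_*g$ is isotopic to $g$ in $\Diff_c(X)$, and $\theta_M(j_*g)=\theta_M(g)$.
\end{proof}

\begin{prop}\label{prop:contact}
If $F\in\PP(M,\xi)$ and $F_+$ is contact isotopic to the identity, then $\theta_M(F)=0$.
\end{prop}

\begin{proof}
Lift a contact isotopy from $\id$ to $F_+$, and cut off its Hamiltonian near the negative end. This produces a path $G_s$ in $\PP(M,\xi)$ with $G_0=\id$ and $(G_1)_+=F_+$. Then $g=G_1^{-1}\circ F$ is a compactly supported symplectomorphism of $\S M$, and $\theta_M(g)=\theta_M(F)$.

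Extend $g$ by the identity to $X$. The complement of a large set $\S^1\times(\text{ball})$ has connected preimage in $\R^{2n}$. The lift of $g$ which is the identity on this preimage therefore belongs to $\mathcal G(X)$. By theorem \ref{thm:vanishing} and theorem \ref{thm:HW}(3), we get $\theta_Z(g)=\theta(\Sigma_QK_g)=0$. Lemma \ref{lem:direction} concludes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:contact}]
Let $\Gamma\subset\pi_0\Cont(M,\xi)$ be the group of classes whose symplectization is Hamiltonian isotopic to the identity. By proposition \ref{prop:mazur}, it is the image of $\pi_0\PP(M,\xi)$. By proposition \ref{prop:contact}, the formula
\[\Theta[F_+]=\theta_M(F)\]
defines a homomorphism $\Theta:\Gamma\to A(\Z)$.

For each $v\geq1$, choose $P_v\in\PP(M)$ with $\theta(P_v)=e_v$. Theorem \ref{thm:CE} provides $F_v\in\PP(M,\xi)$ in the smooth class of the double $DP_v$. The top of a double is the identity, so $(F_v)_+$ is smoothly isotopic to the identity. Since $M$ is parallelizable,
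\[\Theta[(F_v)_+]=e_v+e_{-v}.\]
Thus $\Theta$ takes infinitely many values on smoothly trivial classes.

It remains to remove the formal obstruction. Let $\Xi$ be the space of contact structures on $M$ and $\mathcal J$ the space of almost contact structures, both based at $\xi$. Gray's theorem gives a connecting homomorphism $\partial:\pi_1\Xi\to\pi_0\Cont(M,\xi)$, whose image consists of the smoothly trivial classes. Put $\Pi=\partial^{-1}(\Gamma)$ and let $\Pi_0$ be the kernel of $\Pi\to\pi_1\mathcal J$. Then $\partial\Pi_0$ is the group in the statement of the theorem.

The space $\mathcal J$ is the space of sections of a bundle over $M$. The relevant component of the fibre has the homotopy type of the simply connected closed manifold $\SO(2n-1)/\mathrm U(n-1)$, whose homotopy groups are finitely generated. Induction over the skeleta of $M$ shows that $\pi_1\mathcal J$ is polycyclic. Hence its subgroup $\Pi/\Pi_0$ is finitely generated. The $\Z/2$-vector space $\Theta(\partial\Pi)/\Theta(\partial\Pi_0)$ is a quotient of this subgroup, so it is finite. As $\Theta(\partial\Pi)$ is infinite, so is $\Theta(\partial\Pi_0)$.
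\end{proof}

\paragraph{\textbf{Symplectomorphisms of tori}}

Let $n\geq3$ and $X=\TT^{2n}$. Let $H$ be any linear function with $H(\Z^{2n})=\Z$. It induces a splitting $X=Z\times\R/\Z$, in which $Z$ is a torus of dimension $2n-1$ and $\alpha=\d t$. We identify $\R$ with the interval $(0,1)$, so that elements of $\Diff_c(Z\times\R)$ become diffeomorphisms of $X$.

\begin{prop}\label{prop:slab}
Let $g\in\Diff_c(Z\times(0,1))$. If, as a diffeomorphism of $X$, the map $g$ acts trivially on homology and is isotopic to a symplectomorphism, then $\theta_Z(g)=0$.
\end{prop}

\begin{proof}
The function $K=t\circ g-t$ on $Z\times(0,1)$ extends by zero to an element of $\EE(X,\d t)$. It equals $H\circ\tilde g-H$ for a suitable lift $\tilde g$ of $g$, and $\tilde g$ commutes with $\Z^{2n}$. Lifting the isotopy, we join $K$ in $\EE(X,\d t)$ to $K_{g'}$ for some $g'\in\mathcal G(X)$. By theorem \ref{thm:vanishing}, there is a path $(K_\tau)_{\tau\in[0,1]}$ in $\EE(X\times\R^k,\d t+\d Q)$ with $K_0=0$ and $K_1=\Sigma_QK$. We regard the $K_\tau$ as functions on $Z\times\R\times\R^k$ which are $1$-periodic in $t$. The function $K_1$ vanishes near the integer levels of $t$.

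The forms $\d t+\d Q+\d K_\tau$ are uniformly bounded away from zero, and $\partial_\tau K_\tau$ is bounded. Choose a function $\rho:\R\to[0,1]$ with very small derivative, equal to $0$ for $t\leq0$ and to $1$ for $t\geq N-2$, where $N$ is a large integer. For $s\in[0,1]$ and $l\in\{N,N+1\}$, set
\[L_{s,l}(x,t,\eta)=\begin{cases}K_{\rho(t-s)}(x,t,\eta)&\text{if }t\leq l,\\ 0&\text{if }t\geq l.\end{cases}\]
These functions are smooth and compactly supported. Since $\rho'$ is small, they belong to $\EE(Z\times\R\times\R^k,\d t+\d Q)$. We compute $\theta(L_{0,N+1})$ in two ways.

First, $L_{0,N+1}$ is joined to $L_{1,N+1}$ by varying $s$. By periodicity, $L_{1,N+1}$ is a translate of $L_{0,N}$. Hence $\theta(L_{0,N+1})=\theta(L_{0,N})$.

Second, $L_{0,N+1}$ is the sum of $L_{0,N}$, supported in $\{t<N\}$, and a single copy of $\Sigma_QK$, supported in $\{N<t<N+1\}$. We may translate this copy upwards until the two supports are separated by a level of $t+Q$. Hence $\theta(L_{0,N+1})=\theta(L_{0,N})+\theta_Z(g)$.

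Comparing the two computations gives $\theta_Z(g)=0$.
\end{proof}

To place an arbitrary mapping class in such a slab, we use the linear symplectomorphisms of the torus. The group $\Sp(2n,\Z)$ acts on $A=A(\Z^{2n})$ by permuting the basis, and this action commutes with the involution.

\begin{lem}\label{lem:transvection}
Let $x\in A$ satisfy $x\neq\bar x$. Then the $\Sp(2n,\Z)$-submodule generated by $x$ contains an element $x'\neq\overline{x'}$ which is a sum of basis elements $e_v$ with all the $v$ in one rational hyperplane.
\end{lem}

\begin{proof}
Choose $v_0$ such that $e_{v_0}$ appears in $x+\bar x$. Let $v_1,\dots,v_r$ be the vectors appearing in $x$ which are not on the line $\Q v_0$. As $n\geq2$, a generic rational Lagrangian subspace $L$ meets trivially this line and each plane $\Q v_0+\Q v_i$. The linear forms $\omega(v_0,\cdot)$ and $\omega(v_i,\cdot)$ are then independent on $L$. So there are integer vectors $w_i\in L$ with
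\[\omega(v_i,w_i)=0,\qquad\omega(v_0,w_i)\neq0.\]
The transvections $T_i(v)=v+\omega(v,w_i)w_i$ lie in $\Sp(2n,\Z)$, and they commute because $L$ is isotropic. Put $\mathcal D=\prod_i(1+T_i)$ and $x'=\mathcal Dx$.

Since $T_i$ fixes $\pm v_i$, the operator $\mathcal D$ kills $e_{\pm v_i}$. For a non-zero integer vector $v\in\Q v_0$, computing in the group ring gives
\[\mathcal De_v=e_v\prod_i\big(1+e_{\omega(v,w_i)w_i}\big).\]
This is non-zero because $(\Z/2)[\Z^{2n}]$ is a domain. It is supported in the coset $v+L$, which does not contain $0$, and different $v\in\Q v_0$ give different cosets. Therefore $x'+\overline{x'}=\mathcal D(x+\bar x)\neq0$. Moreover $x'$ is supported in $\Q v_0+L$, a subspace of dimension $n+1<2n$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:torus}]
By theorem \ref{thm:HW}(1), $\theta$ identifies $\pi_0\PP(X)$ with $A$. Taking the top thus defines a surjective homomorphism $b:A\to\mathcal N$. It is equivariant for the action of $\Sp(2n,\Z)$ on $\mathcal N$ by conjugation.

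If $x=\bar x$, then $x=y+\bar y$ for some $y$, because the involution acts freely on the basis. In that case $x$ is the invariant of a double, so $b(x)$ is trivial.

(1) Let $B\subset A$ be the set of $x$ such that the class $b(x)$ contains a symplectomorphism. It is an $\Sp(2n,\Z)$-submodule. We claim that every $x\in B$ satisfies $x=\bar x$. If not, lemma \ref{lem:transvection} provides $x'\in B$ with $x'\neq\overline{x'}$, supported in the kernel of a linear function $H$ with $H(\Z^{2n})=\Z$. With $Z$ as above, this means that $x'\in A(\pi_1Z)$.

As $\dim Z\geq5$, there is $P\in\PP(Z)$ with $\theta(P)=x'$. Implant $\sigma P$ in $X$ through $Z\times\R\simeq Z\times(0,1)$. By theorem \ref{thm:HW}(2) and (4), the class $b(x')$ is represented by the diffeomorphism $DP$ of $Z\times(0,1)$. This diffeomorphism acts trivially on the homology of $X$, being pseudo-isotopic to the identity, and it is isotopic to a symplectomorphism since $x'\in B$. But
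\[\theta_Z(DP)=x'+\overline{x'}\neq0,\]
which contradicts proposition \ref{prop:slab}. The claim follows. Hence $b(B)$ is trivial, which is (1).

Since $\ker b\subset B$, we have also shown that $\mathcal N\simeq A/\{x:x=\bar x\}$. This is the $\Z/2$-vector space with basis the pairs $\{v,-v\}$, $v\neq0$. Every non-zero element of it has an infinite orbit under $\Sp(2n,\Z)$.

(2) Let $\mathcal S\subset\pi_0\Diff(X)$ be the group of classes containing a symplectomorphism which acts trivially on homology. By (1) it meets $\mathcal N$ trivially, so it is finite by theorem \ref{thm:Hatcher}. By the same theorem, its image in $\pi_0\operatorname{Homeo}(X)$ lies in a copy of $\mathcal N$. This image is finite and invariant under conjugation by $\Sp(2n,\Z)$. It is therefore trivial.

(3) The tangent bundle of $X$ is trivialized, and the elements of $\mathcal N$ are homotopic to the identity. So $g\mapsto\d g$ defines a homomorphism from $\mathcal N$ to $\pi_0\Map(X,\GL(2n,\R))$. The target is polycyclic, again by induction over skeleta, and $\mathcal N$ is an infinite $\Z/2$-vector space. Hence the kernel $\mathcal N_0$ has finite index in $\mathcal N$ and is infinite.

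If $[g]\in\mathcal N_0$, the form $g^*\omega$ is cohomologous to $\omega$. A null-homotopy of $\d g$ joins it to $\omega$ through non-degenerate $2$-forms. Suppose that $g_1^*\omega$ and $g_2^*\omega$ are joined by a path of cohomologous symplectic forms, where $[g_1],[g_2]\in\mathcal N_0$. By Moser's theorem, $g_1\circ g_2^{-1}$ is isotopic to a symplectomorphism, and (1) gives $[g_1]=[g_2]$. The forms $g^*\omega$, one for each class in $\mathcal N_0$, are thus the required ones.
\end{proof}

\end{document}
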